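# Quantum walks: Brownian extrema govern the transitions between disordered topological phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper describes the boundary between two symmetry protected topological phases of a one-dimensional quantum walk with independent random coins. We prove that, on this boundary, the states near a protected point $\pm1$ sit at the extrema of a Brownian motion and tunnel between them in pairs. This is the infinite-randomness fixed point predicted by strong disorder renormalization. The result holds for coins of any size, for every bounded coin density of compact support, and for all five symmetry types with a non-trivial index. It yields three laws with exact constants: the Dyson singularity of the density of states, the spreading of the walker, whose time-averaged mean square displacement grows like $\log^2t$, and the Refael–Moore formula for the entanglement entropy. The same proof gives the last formula for the random XX spin chain.

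## 1. Introduction

The topological phases of one-dimensional symmetric quantum walks are well understood when the essential spectrum has gaps at $\pm1$. They are labelled by symmetry indices [2], which Cedzich, Geib, Grünbaum, Velázquez, Werner and Werner [1] expressed through matrix Schur functions. The purpose of their method is to do without translation invariance. For gapped Hamiltonians a classification of this kind now exists in every dimension [3].

The main physical source of broken translation invariance is disorder, and disorder fills the gaps near a phase boundary. The phases survive because the new states are localized [4, 5, 6]. However, a transition can no longer be recognized by the closing of a gap. One then wants to know what happens at the transition, and how much of it depends on the model.

Physics has a precise conjectural answer. Dyson [7] found a density of states diverging like $1/(\varepsilon|\log\varepsilon|^3)$ in a solvable chain. Fisher [8] explained such behaviour by an infinite-randomness fixed point, at which the system breaks into resonating pairs of all lengths. The same fixed point is expected for any number of channels and in every symmetry class with non-trivial phases [9, 10, 11]. Its signatures have been seen numerically in quantum walks [12, 13]. It is predicted to cause logarithmically slow spreading [13, 14, 15] and a logarithmic entanglement entropy with a universal coefficient [16, 17].

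The rigorous results closest to ours concern the spectrum of scalar chains. Kotowski and Virág [18] proved the Dyson singularity for general random hopping. De Moor, Sadel and Schulz-Baldes [19] related it to topological transitions in models with $2\times2$ transfer matrices. Bovier and Faggionato [20] described the small eigenvalues of Sinai's classical walk by Brownian extrema. As far as we know, universality in the number of channels and the symmetry class has remained open. So have the exact spreading and entropy laws, even for one channel.

We prove all three. Suppose for the moment that exactly one of the points $\pm1$ is critical. The model then enters only through a variance $\sigma^2$ and a multiplicity $m\in\{1,2\}$.

- The number of states per cell within distance $\varepsilon$ of the critical point is asymptotic to $m\sigma^2/\log^2\varepsilon$ (Theorem 4.3).
- The time-averaged position distribution has an explicit scaling limit on the scale $\log^2t$. Summed over the initial states of a cell, its first two absolute moments are asymptotic to $\frac m3\log\log t$ and $\frac{7m}{90\sigma^2}\log^2t$ (Theorem 6.2).
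- The mean entanglement entropy of $L$ cells is asymptotic to $\frac{m\log2}{3}\log L$ (Theorem 6.3).

Two observations replace the renormalization group. First, a walk $W$ is a normal operator, so its spectrum near $1$ is controlled by the norms $\|(W-1)\psi\|$. On a logarithmic scale these norms survive the non-unitary change of frame that diagonalizes the transfer matrices. This reduces every model to one scalar random landscape. Second, a stretch on which the landscape happens to rise steadily blocks all nearby quasi-energies at once. Such barriers give localization on the sharp length scale, uniformly in time.

Sect. 2 introduces the walks and Sect. 3 the landscape. Sect. 4 describes the spectrum, and Sect. 5 proves localization. The spreading and entropy laws follow in Sect. 6. Sect. 7 treats split-step walks and the XX chain.

## 2. Disordered symmetric quantum walks in 1D

The Hilbert space is $\bigoplus_{x\in\mathbb Z}\mathcal H_x$, with **cells** $\mathcal H_x=\mathcal H_x^\uparrow\oplus\mathcal H_x^\downarrow=\mathbb C^d\oplus\mathbb C^d$ and cell projections $P_x$. As in [1], we write a split-step walk with coins of size $2d$ as
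$$W=\tilde\gamma\gamma,\qquad \gamma=\bigoplus_x\gamma_x,\qquad\tilde\gamma=\bigoplus_x\tilde\gamma_x .$$
The unitary $\gamma_x$ acts on $\mathcal H_x$. The unitary $\tilde\gamma_x$ acts on $\mathcal H_{x-1}^\downarrow\oplus\mathcal H_x^\uparrow$, whose projection we call $\tilde P_x$.

In $d\times d$ blocks put
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad U(d,d)=\{T:T^*JT=J\}.$$
Unitary coins $\Theta$ with invertible off-diagonal blocks correspond bijectively to **transfer matrices** $T\in U(d,d)$ by
$$\Theta(i_L,i_R)=(o_L,o_R)\iff T(i_L,o_L)=(o_R,i_R).$$
Let $T_x$ and $\tilde T_x$ be the transfer matrices of $\gamma_x$ and $\tilde\gamma_{x+1}$.

Five types of the tenfold way have non-trivial indices [2]. They are listed below. Here $\mathcal C$ is complex conjugation. For even $d$, the matrix $\Omega$ acts on each copy of $\mathbb C^d$ as a direct sum of blocks $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

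| Type | Chiral | Particle-hole | Condition on $T$ | Group | $m$ |
|---|---|---|---|---|---|
| AIII | $\gamma$ | none | $TX=XT$ | $GL(d,\mathbb C)$ | 1 |
| BDI | $\gamma$ | $\mathcal C$ | $TX=XT$, $T$ real | $GL(d,\mathbb R)$ | 1 |
| CII | $\gamma$ | $\Omega\mathcal C$ | $TX=XT$, $\bar T=\Omega T\Omega^{-1}$ | $GL(d/2,\mathbb H)$ | 2 |
| D | none | $\mathcal C$ | $T$ real | $O(d,d)$ | 1 |
| DIII | $\Omega\gamma$ | $\mathcal C$ | $TX\Omega=X\Omega T$, $T$ real | $O(d,\mathbb C)$ | 2 |

The first row consists of the chiral walks of [1]. Fix a row, and let $G$ be the identity component of its group. We assume throughout:

(a) The matrices $T_x,\tilde T_x$ are independent and lie in $G$.

(b) The laws of $T_x$ and of $\tilde T_x$ do not depend on $x$.

(c) Both laws have bounded densities of compact support with respect to Haar measure.

The letters $C,c$ denote positive constants that may depend on these laws. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms.

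For a sequence $\psi$ and a point $z$ of the unit circle $\mathbb T$, set
$$u(x)=\big(\psi_x^\uparrow,(\gamma\psi)_x^\uparrow\big),\qquad M_x(z)=Z\tilde T_xZT_x,\qquad Z=\operatorname{diag}(z^{-1/2},z^{1/2}).$$
The $M_x(z)\in U(d,d)$ are i.i.d. and are Laurent polynomials in $z$ of degree one. By definition,
$$T_xu(x)=\big((\gamma\psi)_x^\downarrow,\psi_x^\downarrow\big),\qquad \tilde T_x\big((\gamma\psi)_x^\downarrow,(W\psi)_x^\downarrow\big)=\big((W\psi)_{x+1}^\uparrow,(\gamma\psi)_{x+1}^\uparrow\big).$$
Insert $W\psi=z\psi+(W-z)\psi$ and use that the diagonal blocks of $\tilde T_x$ have contractive inverses. This gives, with deterministic constants,
$$\|u(x)\|\asymp\|P_x\psi\|,\qquad\|u(x+1)-M_x(z)u(x)\|\asymp\|\tilde P_{x+1}(W-z)\psi\|.\tag{1}$$

Write $M_{[x,y)}=M_{y-1}\cdots M_x$, and let $s_1\ge\dots\ge s_{2d}$ denote singular values. In $U(d,d)$ they come in reciprocal pairs, so $s_d\ge1$. We call $\zeta\in\{1,-1\}$ **critical** if $n^{-1}\mathbb E\log s_d(M_{[0,n)}(\zeta))\to0$. Its **variance** is then
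$$\sigma_\zeta^2=\lim_{n\to\infty}n^{-1}\,\mathbb E\log^2s_d\big(M_{[0,n)}(\zeta)\big).$$
Lemma 3.1 shows that this limit exists and is positive.

The matrix $-M_x(-1)=J\tilde T_xJT_x$ also has a bounded density of compact support on $G$. After replacing $u(x)$ by $(-1)^xu(x)$, the point $-1$ is therefore treated exactly like $1$. We give the arguments for $\zeta=1$, and write $\Delta=W-1$ and $\sigma=\sigma_\zeta$.

## 3. Transfer matrices and Brownian extrema

Split $\mathbb C^d$ into $d/m$ consecutive blocks of $m$ coordinates. Let $E_{\pm j}\subset\mathbb C^{2d}$ consist of the vectors $(v,\pm v)$ with $v$ in the $j$-th block. The index $i$ will run over $\pm1,\dots,\pm d/m$.

**Lemma 3.1.** *There are a stationary sequence $g_x\in G$, numbers $\lambda_i=-\lambda_{-i}$ and random functions $V_i=-V_{-i}$ on $\mathbb Z$, with $V_i(0)=0$, such that:*

*(i) $g_{x+1}^{-1}M_x(1)g_x$ acts on each $E_i$ as $e^{V_i(x+1)-V_i(x)}$ times a unitary.*

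*(ii) $V_i(x)-\lambda_ix$ differs by a bounded amount from a sum of bounded, stationary, ergodic martingale differences of non-zero variance.*

*(iii) The stationary variables*
$$w_x=\log\|g_x\|+\sum_{i:\lambda_i>0}\ \sup_{y\ge x}\Big(V_i(x)-V_i(y)+\tfrac12\lambda_i(y-x)\Big)$$
*have exponential tails.*

*(iv) The numbers $\lambda_1,\dots,\lambda_{d/m}$ are distinct. The point $1$ is critical exactly when one of them vanishes, and the corresponding variance in (ii) is then $\sigma^2$.*

*Proof.* The group $G$ is reductive and closed under adjoints. The matrices acting as $\pm H_j$ on $E_{\pm j}$, for $H\in\mathbb R^{d/m}$, form a Cartan subspace $\mathfrak a$. Take an Iwasawa decomposition $G=\mathsf K\exp(\mathfrak a)\mathsf N$ with $\mathsf K$ unitary. Let $o$ be the base point of the flag manifold and $o'$ the opposite flag. The Iwasawa cocycle $H$ is defined by $Tk\in\mathsf K\exp(H(T,ko))\mathsf N$.

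The law $\mu$ of $M_x=M_x(1)$ has a density, so it is Zariski dense. We use three classical facts about compactly supported Zariski dense laws [21, Chapters 10–13].

- There is a unique stationary measure $\pi$ on flags. Its images under $M_{x-1}\cdots M_{x-n}$ converge almost surely to a point mass, at a flag $\xi_x$.
- The Lyapunov vector $\lambda=\iint H\,d\mu\,d\pi$ lies in the open Weyl chamber.
- There is a bounded function $\varphi$ with $\int[H(T,\xi)+\varphi(T\xi)]\,d\mu(T)=\lambda+\varphi(\xi)$.

The matrices $M_x^{-1},M_{x+1}^{-1},\dots$ define a flag $\xi_x'$ in the same way. Then $\xi_{x+1}=M_x\xi_x$ and $\xi'_{x+1}=M_x\xi'_x$. The flags $\xi_x$ and $\xi_x'$ are independent. They have bounded densities because $\mu$ does, so they are almost surely in general position.

Choose $k_x\in\mathsf K$, as a function of $\xi_x$, with $\xi_x=k_xo$. There is a unique $n_x\in\mathsf N$ with $\xi_x'=k_xn_xo'$. Put $g_x=k_xn_x$. The matrix $g_{x+1}^{-1}M_xg_x$ fixes $o$ and $o'$. It is therefore $\exp H(M_x,\xi_x)$ times a unitary commuting with $\mathfrak a$. This is (i), with $V_j(x+1)-V_j(x)=H_j(M_x,\xi_x)$.

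The martingale differences in (ii) are the components of
$$H(M_x,\xi_x)-\lambda+\varphi(\xi_{x+1})-\varphi(\xi_x).$$
Given $\xi_x$, the pair $(H(M_x,\xi_x),\xi_{x+1})$ has a joint density, by the Iwasawa decomposition. Hence no component vanishes almost surely.

The matrix $n_x$ is a semialgebraic function of $k_x^{-1}\xi_x'$, which has a bounded density. Thus $\mathbb P(\|g_x\|>R)\le CR^{-c}$. Azuma's inequality handles the other terms in (iii).

The differences $H_j-H_k$ are roots, so the $\lambda_j$ are distinct. Since $\|g^{-1}\|=\|g\|$ in $U(d,d)$, part (i) gives
$$\log s_d(M_{[0,n)})=\min_i|V_i(n)|+O(w_0+w_n).$$
Together with (ii) and (iii), this proves (iv). ∎

Criticality is what separates the phases. The next proposition is the version for walks of a relation known for chiral Hamiltonians [4].

**Proposition 3.2.** *Suppose that $1$ is not critical, and let $\nu=\#\{j>0:\lambda_j<0\}$. Decouple the walk by setting $\tilde\gamma_0=1$. Almost surely, the symmetry index of the $1$-eigenspace of the right half is $m\nu$, read modulo $2m$ in types D and DIII. Consider a weakly continuous path of laws satisfying (a)–(c) and supported in a fixed compact set. If this index changes along the path, then $1$ is critical somewhere on it.*

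*Proof.* The boundary condition is $u(0)\in\bigoplus_{j>0}E_j$. Square summability means $u(0)\in g_0\bigoplus_{\lambda_i<0}E_i$.

In the first three types the index is the trace of $\gamma$ on the eigenspace [1, 2]. Here $G$ preserves $\bigoplus_{j>0}E_j$. So the eigenspace has dimension $m\nu$, and $\gamma=1$ on it.

In the last two types the index is the dimension modulo $2m$. The two subspaces are maximal isotropic for a quadratic form preserved by $G$, which is real in type D and complex in type DIII. The parity of the dimension of their intersection, over that field, is constant when $g_0$ is deformed to $1$.

Finally, $\lambda$ depends continuously on $\mu$ because the stationary measure is unique. ∎

At a critical point we write $V=V_j$ for the index $j>0$ with $\lambda_j=0$, and call $V$ the **landscape**. Let $h\to\infty$ with $h^2\in\mathbb N$. The martingale invariance principle applies to $V$. By Skorokhod's theorem we may realize one copy of the walk for each $h$ so that, almost surely,
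$$h^{-1}V(\lfloor h^2s\rfloor)\to B(s)\ \text{ locally uniformly},\qquad h^{-1}\max_{|x|\le h^3}w_x\to0.\tag{2}$$
Here $B$ is a two-sided Brownian motion of variance $\sigma^2$ per unit length.

A point $a$ is an **$r$-maximum** if, on each side of $a$, the path reaches $B(a)-r$ before it exceeds $B(a)$. An $r$-minimum is an $r$-maximum of $-B$. The **depth** $\varrho(a)$ of a local extremum is the largest such $r$. A bounded interval contains finitely many $r$-extrema. As $r$ grows, they disappear in adjacent **pairs** $\{a,a^*\}$, with
$$\varrho(a)=\varrho(a^*)=|B(a)-B(a^*)|.$$

Neveu and Pitman [22] showed that the $r$-extrema form a stationary renewal process of intensity $\sigma^2/r^2$. The height differences between consecutive ones exceed $r$ by independent exponential variables of mean $r$. Conditionally on zero excess, the distance between the two extrema has the law of $r^2\ell/\sigma^2$, where
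$$\mathbb E\,e^{-q\ell}=\frac{\sqrt{2q}}{\sinh\sqrt{2q}},\qquad\mathbb E\,\ell=\frac13,\qquad\mathbb E\,\ell^2=\frac7{45}.$$
Thus distinct pairs have distinct depths almost surely. Pairs with depth in $dr$ have intensity $\sigma^2r^{-3}dr$ and length distributed as $r^2\ell/\sigma^2$, which is Fisher's fixed point law [8]. Define
$$F(y)=\frac12\,\mathbb E(\ell-y)_+=\frac2{\pi^2}\sum_{n\ge1}\frac{(-1)^{n-1}}{n^2}e^{-\pi^2n^2y/2},\qquad F(0)=\frac16 .$$
Integrating the intensity gives
$$\mathbb E\,\#\{a\in[0,1]:\varrho(a)<r,\ |a-a^*|>1\}=2\sigma^2\int_0^r\mathbb P(s^2\ell>\sigma^2)\frac{ds}{s^3}=2F(\sigma^2/r^2).\tag{3}$$

The next three sections establish the following picture.

(A) Each extremum $a$ carries $m$ states near the cell $h^2a$, at spectral distance $e^{-\varrho(a)h+o(h)}$ from $1$.

(B) States at such spectral distances stay within $O(h^2)$ cells of their starting point for all times.

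(C) The states at $a$ and $a^*$ are in resonance, so a walker starting at one of them spends half its time at the other.

## 4. Brownian representation of the spectrum

For an interval $I\subset\mathbb R$, let $P[I]$ project onto the cells $x\in h^2I$. Put
$$Q_r=\mathbf 1\big(|\Delta|\le e^{-rh}\big).$$

Let $\|\psi\|\le1$ and $\|\Delta\psi\|\le\varepsilon$, and let $v_i(x)$ be the $E_i$-component of $g_x^{-1}u(x)$. Work in an interval of cells on which $w_x\le w$. By (1), $v_i$ solves the diagonal recursion of Lemma 3.1(i), up to errors $Ce^w\varepsilon$. Let $v_i^y$ be the exact solution that agrees with $v_i$ at $y$. Variation of constants gives
$$\|v_i^y(x)\|\le Ce^{w+V_i(x)-V_i(y)},\qquad\|v_i(x)-v_i^y(x)\|\le C|x-y|\,\varepsilon\,e^{w+V_i(x)-\min_{[x,y]}V_i}.\tag{4}$$
If $\lambda_i\ne0$, take $y=x+h^2\operatorname{sgn}\lambda_i$. Then
$$\|v_i(x)\|\le Ch^2e^{2w}\big(\varepsilon+e^{-ch^2}\big).\tag{5}$$
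So only the two critical components can carry weight. We first use this to bound the number of states.

**Lemma 4.1.** *Every moment of $\|Q_1P[0,1)\|_1$ is bounded uniformly in large $h$. If $1$ is not critical, every moment is $O(e^{-ch})$. In both cases $1$ is almost surely not an eigenvalue of $W$.*

*Proof.* Outside an event of probability $Ce^{-ch}$ we have $w_x\le h/20$ for $|x|\le3h^2$. On that exceptional event we use the trivial bound $2dh^2$.

In the critical case, divide $[0,h^2)$ into $n$ pieces, starting a new piece whenever $V$ has moved by $h/4$. By Doob's inequality, each such waiting time exceeds $ch^2$ with conditional probability at least $1/2$. Hence all moments of $n$ are bounded. In the non-critical case put $n=0$.

Apply (5), and apply (4) on each piece, with $\varepsilon=e^{-h}$. For every unit vector $\psi$ in the range of $Q_1$, the vector $P[0,1)\psi$ lies within $e^{-h/4}$ of a fixed subspace of dimension $2mn$. Therefore
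$$\|Q_1P[0,1)\|_1\le2mn+2dh^2e^{-h/4}.$$
This proves the moment bounds. They imply $\mathbb E\operatorname{tr}P_0Q_1\le Ch^{-2}$, which gives the last assertion. ∎

Now let $1$ be critical, and fix a realization in which (2) holds. We write $A\approx A'$ if $\|A-A'\|\le e^{-\delta h}$ for some $\delta>0$ and all large $h$. The number $\delta$ may depend on $B$ and on the fixed parameters. The operators compared have rank $O(h^2)$, so the choice of norm is irrelevant.

Let $a$ be a local maximum of $B$. Let $I_a$ be the interval between the nearest points on either side at which $B=B(a)-\varrho(a)$. The solutions of $\Delta\psi=0$ with $u(x)\in g_xE_j$, restricted to $h^2I_a$, form an $m$-dimensional space. Call its projection $\Pi_a$. For minima, use $-B$ and $E_{-j}$.

A unit vector $\phi$ in the range of $\Pi_a$ satisfies
$$\|P_x\phi\|=e^{-h|B(x/h^2)-B(a)|+o(h)},\qquad x\in h^2I_a.$$
It is therefore exponentially small outside any fixed rescaled neighbourhood of $a$, and $\Pi_a\Pi_b\approx0$ for $a\ne b$. The vector $\Delta\phi$ is supported at the two ends of $h^2I_a$, where $\phi$ has size $e^{-\varrho(a)h+o(h)}$. Since $\Delta$ is normal, we obtain
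$$\|\Delta\Pi_a\|=\|\Pi_a\Delta\|\le e^{-\varrho(a)h+o(h)},\qquad\|\Pi_a\Delta\Pi_a\|\le e^{-2\varrho(a)h+o(h)}.\tag{6}$$
Trial states attached to extrema are familiar from the scalar theory [20]. The next result says that they account for all states near $1$.

**Proposition 4.2.** *Let $r>0$ and let $I$ be a bounded interval. Suppose that its endpoints are not $r$-extrema and that it contains no extremum of depth exactly $r$. Then*
$$P[I]\,Q_r\approx\sum_{a\in I,\ \varrho(a)>r}\Pi_a.$$

*Proof.* Call the sum $\Pi$. By (6),
$$\|(1-Q_r)\Pi_a\|\le e^{rh}\|\Delta\Pi_a\|\le e^{-(\varrho(a)-r)h+o(h)}.$$
Hence $\Pi P[I]Q_r\approx\Pi Q_r\approx\Pi$. It remains to show that $P[I]\psi$ is exponentially close to a sum of vectors from the ranges of the $\Pi_a$, uniformly over unit vectors $\psi=Q_r\psi$.

We use (4) and (5) with $\varepsilon=e^{-rh}$ and $w=o(h)$. The non-critical components are exponentially small.

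Consider $v_j$. If $s\in\bar I$ is not an $r$-maximum, there is a point $s'$ with
$$B(s')>B(s),\qquad\min_{[s,s']}B>B(s)-r.$$
These strict inequalities persist near $s$. Taking $y=\lfloor h^2s'\rfloor$ in (4) shows that $v_j$ is exponentially small on a rescaled neighbourhood of $s$.

If $a\in I$ is an $r$-maximum, take a small neighbourhood on which $B$ oscillates by less than $r$, and put $y=\lfloor h^2a\rfloor$. By (4), $v_j$ is exponentially close to $v_j^y$ on this neighbourhood. On the rest of $h^2I_a$, the solution $v_j^y$ is exponentially small. Its restriction to $h^2I_a$ corresponds to a vector in the range of $\Pi_a$.

Finitely many of these neighbourhoods cover $\bar I$. The same argument with $-B$ treats $v_{-j}$. Returning to the original frame costs a factor $e^{o(h)}$, which completes the proof. ∎

For fixed $I$ and $r$ the hypotheses hold almost surely. We take traces and use Lemma 4.1 for uniform integrability. This gives the first main result.

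**Theorem 4.3.** *Let $\zeta$ be critical. Then, jointly in law for finitely many bounded intervals $I$ and levels $r>0$,*
$$\operatorname{tr}P[I]\,\mathbf 1\big(|W-\zeta|\le e^{-rh}\big)\longrightarrow m\cdot\#\{r\text{-extrema of }B\text{ in }I\},$$
*where $B$ has variance $\sigma_\zeta^2$. The expectations converge as well. In particular,*
$$\mathbb E\operatorname{tr}P_0\,\mathbf 1\big(|W-\zeta|\le\varepsilon\big)\sim\frac{m\sigma_\zeta^2}{\log^2\varepsilon}\qquad(\varepsilon\to0).$$

## 5. Barriers and localization near the protected points

Proposition 4.2 does not exclude tunnelling between distant pairs of almost equal depth. We now control it for all times.

Call a subspace of $\mathbb C^{2d}$ **Lagrangian** if it is the graph of a unitary on $\mathbb C^d$. For an interval $\Lambda$ of cells put
$$\tau_\Lambda(z)=1/s_d(M_\Lambda(z))\le1.$$
The Cartan decomposition of $U(d,d)$ provides Lagrangian subspaces $S_\Lambda$ and $U_\Lambda$ with two properties. The matrix $M_\Lambda$ maps $S_\Lambda^\perp$ onto $U_\Lambda$, expanding by at least $1/\tau_\Lambda$. It maps $S_\Lambda$ onto $U_\Lambda^\perp$, with norm at most $\tau_\Lambda$.

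Two random cells put such subspaces in general position, at a cost which is polynomial in the distance to $\pm1$.

**Lemma 5.1.** *For Lagrangian subspaces $U,S$, let $\alpha$ be the least singular value of $P_{S^\perp}M_{[0,2)}(z)|_U$. There is $\beta\in(0,1)$ such that, uniformly in $U$, $S$ and $z\in\mathbb T\setminus\{\pm1\}$,*
$$\mathbb E\,\alpha^{-\beta}\le C|z^2-1|^{-C}.$$

*Proof.* Let $U$ and $S$ be the graphs of $Y$ and $Y'$. Then $\alpha\ge c|p|$, where
$$p=\det\Big[\begin{pmatrix}Y'&-1\end{pmatrix}M_{[0,2)}(z)\begin{pmatrix}1\\Y\end{pmatrix}\Big]$$
is a polynomial of bounded degree on $G^4$.

We claim that $p\not\equiv0$ for $z\ne\pm1$. Take all four transfer matrices of the form $e^{tX}$, which lies in $G$ in every type. On graphs, $Z$ multiplies $Y$ by $z$. The matrix $e^{tX}$ acts by a scalar Möbius map, which fixes $\pm1$ and attracts all other points to $1$ as $t\to\infty$.

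A large first parameter brings the spectrum of $Y$ close to $\{\pm1\}$. After multiplication by $z$ it then avoids $-1$. A large second parameter, followed by $Z$, makes $Y$ as close to the scalar $z$ as we wish. The third parameter moves this scalar along an arc. Setting the fourth to zero, we can thus make the final unitary close to a scalar outside the spectrum of $Y'$. For this choice $p\ne0$.

Let $\|p\|$ be the maximum of $|p|$ over a fixed compact semialgebraic neighbourhood in $G^4$. It is a continuous semialgebraic function of $(z,Y,Y')$ on a compact set. The Łojasiewicz inequality gives $\|p\|\ge c|z^2-1|^C$.

Finally, $p$ lies in a fixed finite-dimensional space of analytic functions on the connected manifold $G^4$. A non-zero element of this space has a non-zero derivative of some order at each point. Compactness and the van der Corput sublevel estimate give $\mathbb P(|p|\le\delta\|p\|)\le C\delta^c$, uniformly in $p$. Any $\beta<\min(c,1)$ will do. ∎

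Let $\Lambda$ lie to the left of $\Lambda'$, with exactly two cells between them. Let $\Lambda''$ be the union of these three parts. Take $\alpha$ from the two middle cells, with $U=U_\Lambda$ and $S=S_{\Lambda'}$. Following vectors of $S_\Lambda^\perp$ through $\Lambda''$ gives
$$\tau_{\Lambda''}\le\tau_\Lambda\tau_{\Lambda'}/\alpha.\tag{7}$$
Now let $u$ solve the recursion on $\Lambda''$, with end values of norm at most $1$, and let $x$ be the first middle cell. Then $u(x)$ is within $\tau_\Lambda$ of $U_\Lambda$, and $u(x+2)$ is within $\tau_{\Lambda'}$ of $S_{\Lambda'}$. Hence
$$\|u(x)\|\le C(\tau_\Lambda+\tau_{\Lambda'})/\alpha.\tag{8}$$
In both estimates Lemma 5.1 applies conditionally on the matrices in $\Lambda\cup\Lambda'$.

We work in the spectral windows
$$A_h=\{z\in\mathbb T:e^{-2h}\le|z-1|\le e^{-h}\}.$$
There $\mathbb E\alpha^{-\beta}\le e^{C_1h}$ for a constant $C_1$. Put $b=(3C_1+2)/\beta$. A **barrier** is an interval $\Lambda$ of $h^2$ cells such that $\tau_\Lambda(z)\le e^{-bh}$ for all $z\in A_h$. This property depends only on the matrices $M_x$ with $x\in\Lambda$.

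**Lemma 5.2.** *Whether or not $1$ is critical, $[0,h^2)$ is a barrier with probability at least $c>0$ for all large $h$.*

*Proof.* Put $\kappa=(b+1)/h$. Require $w_x\le h/20$ on $[0,h^2]$. In the critical case also require $|V(x)-\kappa x|\le h/40$ there. By (2) and the support theorem for Brownian motion, this event has probability bounded below.

On this event, one index $i$ in each pair $\pm j$ satisfies
$$V_i(y)-V_i(x)\ge\kappa(y-x)-h/20,\qquad0\le x\le y\le h^2.$$
Let $u$ be a solution at $z\in A_h$ and put $v(x)=g_x^{-1}u(x)$. It obeys the diagonal recursion with errors at most $Ce^{-9h/10}\|v(x)\|$. Solve for the decaying components from the left and for the growing ones from the right. This gives
$$\|v(x)\|\le e^{h/20}\Big(e^{-\kappa x}\|v(0)\|+e^{-\kappa(h^2-x)}\|v(h^2)\|\Big)+Ce^{-4h/5}\sum_{y=0}^{h^2}e^{-\kappa|x-y|}\|v(y)\|.$$
Multiply by $e^{\kappa\min(x,h^2-x)}$ and take the maximum over $x$. The last term can be absorbed in the left side. At a midpoint $x_0$ we find
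$$\|u(x_0)\|\le Ce^{3h/20-(b+1)h/2}\big(\|u(0)\|+\|u(h^2)\|\big).$$

For $\Lambda=[0,h^2)$ choose a unit singular vector $e\in S_\Lambda^\perp$ with singular value $1/\tau_\Lambda$. Then $Je\in S_\Lambda$ has singular value $\tau_\Lambda$. The solution with $u(0)=\tau_\Lambda e+Je$ has norm at most $2$ at both ends. Its conserved flux is $\langle u,Ju\rangle=2\tau_\Lambda$. Hence $2\tau_\Lambda\le\|u(x_0)\|^2\le e^{-bh}$ for large $h$. ∎

Away from $\pm1$ we only need a positive Lyapunov exponent.

**Lemma 5.3.** *On every closed set $A\subset\mathbb T\setminus\{\pm1\}$ we have $\mathbb E\,\tau_\Lambda(z)^\beta\le Ce^{-c|\Lambda|}$, with constants depending on $A$.*

*Proof.* Fix $z\ne\pm1$. The Zariski closure of the group generated by the support of $M_0(z)$ contains $ZGZG$. Hence it contains $G$ and $Z^{-1}GZ$.

The self-adjoint elements of the Lie algebra of $G$ have the form $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. Conjugation by $Z$ replaces $Y$ by $zY$. Since $z$ is not real, we obtain the full complex span of the allowed $Y$. This span consists of

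- all matrices, in types AIII and D;
- the symmetric matrices, in type BDI;
- the matrices with $Y\Omega$ antisymmetric, in types CII and DIII.

These elements generate $SU(d,d)$, $Sp(2d,\mathbb R)$ and the non-compact simple factor of $SO^*(2d)$, respectively. The remaining generators are unitaries normalizing this simple group. So the closure is reductive, with Cartan subspace $\mathfrak a$, and now each $2H_j$ is a root. Its Lyapunov vector lies in the open Weyl chamber [21], so no Lyapunov exponent vanishes.

It follows that $\mathbb E\,\tau_{[0,n)}(z)^\beta\to0$. Choose $n$ so that this expectation, multiplied by the bound of Lemma 5.1 on $A$, is below $1/2$. The same inequality holds near $z$, and iterating (7) gives exponential decay there. Compactness of $A$ finishes the proof. ∎

We can now prove (B).

**Proposition 5.4.** *(i) For all large $h$ and all $k\in\mathbb Z$,*
$$\mathbb E\sup_{|f|\le\mathbf 1_{A_h}}\big\|P[k,k+1)\,f(W)\,P[0,1)\big\|_1^2\le Ce^{-c|k|^{1/6}}.$$

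*(ii) If a closed set $A\subset\mathbb T$ contains no critical point, then $\mathbb E\sup_{|f|\le\mathbf 1_A}\|P_xf(W)P_0\|_1^2$ decays faster than any power of $|x|$.*

*Proof.* We first work at a fixed $z\in A_h$. Call an interval $\Lambda$ *blocked* if it contains a barrier at least two cells away from both ends. By Lemma 5.2 and independence, it fails to be blocked with probability at most $Ce^{-c|\Lambda|/h^2}$. Sum over the position of the barrier and use (7) twice. This gives
$$\mathbb E\big[\tau_\Lambda^\beta;\ \Lambda\text{ blocked}\big]\le|\Lambda|\,e^{(2C_1-\beta b)h}=|\Lambda|\,e^{-(C_1+2)h}.\tag{9}$$
For $|\Lambda|=h^4$ it follows that $\mathbb E\,\tau_\Lambda^\beta\le e^{-(C_1+1)h}$. Iterating (7) then yields, for every $\Lambda$,
$$\mathbb E\,\tau_\Lambda^\beta\le\exp\big(-h\lfloor|\Lambda|/(h^4+2)\rfloor\big).\tag{10}$$

By Lemma 4.1 it suffices to prove (i) for large $|k|$. Put $L=\lfloor(|k|-1)/2\rfloor h^2$ and define
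$$\omega_x(z)^2=\operatorname{tr}\Big(M_{[x,x+L)}^*M_{[x,x+L)}+\big(M_{[x-L,x)}M_{[x-L,x)}^*\big)^{-1}\Big)^{-1}.$$
Up to a factor $2d$, this is the best constant in the inequality
$$\|u(x)\|^2\le\omega_x(z)^2\big(\|u(x-L)\|^2+\|u(x+L)\|^2\big)\tag{11}$$
for solutions at $z$.

If $L\le h^5$, let $\mathcal G_x$ be the event that $[x-L,x)$ and $[x+2,x+L)$ are both blocked. If $L>h^5$, let $\mathcal G_x$ be the sure event. Combine (8) with (9) in the first case and with (10) in the second. In both cases
$$\mathbb E\big[\omega_x(z)^\beta;\mathcal G_x\big]\le Ce^{-L^{1/5}}.\tag{12}$$
Four barriers suffice to make $\mathcal G_x$ hold for every $x$ in the two blocks appearing in (i). So this happens with probability at least $1-Ce^{-c|k|}$.

Next we pass from a fixed $z$ to all of $A_h$, in the spirit of [23, 24]. Put $\delta=e^{-L^{1/6}}$. On $\mathbb T$, the function $\omega_x^2$ is rational of degree $O(L)$. Hence
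$$\Sigma_x=\{z\in A_h:\omega_x(z)\ge\delta\}$$
is a union of $O(L)$ closed arcs. If $\Sigma_x$ meets $\Sigma_y$, an endpoint of one set lies in the other. For $x$ and $y$ in the two different blocks, $(\Sigma_x,\mathcal G_x)$ and $(\Sigma_y,\mathcal G_y)$ are independent. Therefore (12) gives
$$\mathbb P\big(\mathcal G_x,\ \mathcal G_y,\ \Sigma_x\cap\Sigma_y\ne\emptyset\big)\le CL\,\delta^{-\beta}e^{-L^{1/5}}.$$
There are at most $L^2$ such pairs $(x,y)$. So all these intersections are empty, outside an event of probability $Ce^{-c|k|^{1/6}}$.

Suppose they are empty. Write
$$P_xf(W)P_y=\int f(z)K_z(x,y)\,d\eta(z),$$
with a scalar spectral measure $\eta$. For almost every $z$, the kernel $K_z$ is positive semidefinite and its columns solve $(W-z)\psi=0$. For $z\in A_h$, apply (11) at whichever of $x,y$ has $\omega<\delta$. Then use
$$2\|K_z(x',y')\|_2\le\operatorname{tr}K_z(x',x')+\operatorname{tr}K_z(y',y'),\qquad\int\operatorname{tr}K_z(x',x')\,d\eta=2d.$$
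We obtain $\|P_xf(W)P_y\|_1\le C\delta$. So the norm in (i) is at most $CL^2\delta$.

On the exceptional event that norm is at most $\|Q_1P[0,1)\|_1$. Lemma 4.1 and the Cauchy–Schwarz inequality now give (i).

For (ii), suppose first that $A$ avoids $\pm1$. The same argument applies to single cells, with (12) supplied by (8) and Lemma 5.3. Near a non-critical protected point, Lemma 4.1 also bounds the expectation in (i) by $Ce^{-ch}$. Take the geometric mean of the two bounds and sum over $h=2^n$. ∎

In particular, a walk with no critical point is dynamically localized on its whole spectrum.

## 6. Universal spreading and entanglement

Let $P_{\mathrm F}=\mathbf 1(\operatorname{Im}W<0)$ be the projection onto the negative quasi-energies. We return to the realization (2) and prove (C).

**Proposition 6.1.** *Fix a bounded interval $I$ and levels $0<r_1<r_2$. The following limits hold in probability, simultaneously for all extrema $a\in I$ with $r_1<\varrho(a)<r_2$.*

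*(i) $\sup_{|f|\le1}\|(1-\Pi_a-\Pi_{a^*})f(W)\Pi_a\|_1\to0$.*

*(ii) $\|\Pi_{a^*}P_{\mathrm F}\Pi_a\|_2^2\to m/4$.*

*(iii) If $t\ge e^{r_2h}$, then $t^{-1}\sum_{n=0}^{t-1}\|\Pi_{a^*}W^n\Pi_a\|_2^2\to m/2$.*

*Proof.* Put $Q=Q_{r_1}-Q_{r_2}$ and $I'=[-k,k]$. With probability tending to one as $k\to\infty$, the interior of $I'$ contains $I_a$ and $I_{a^*}$ for all the extrema in question.

Distinct pairs have distinct depths. Proposition 4.2 therefore gives a window $Q'=Q_{\varrho(a)-\delta}-Q_{\varrho(a)+\delta}$ with
$$P[I']Q'\approx\Pi_a+\Pi_{a^*},\qquad Q'\Pi_a\approx\Pi_a,\qquad Q'\Pi_{a^*}\approx\Pi_{a^*}.\tag{13}$$
These relations also hold for every smaller $\delta>0$. Hence, uniformly in $|f|\le1$,
$$(1-\Pi_a-\Pi_{a^*})f(W)\Pi_a\approx(1-P[I'])f(W)\Pi_a\approx(1-P[I'])f(W)QP[I]\Pi_a.$$
The window of $Q$ is covered by a bounded number of sets $A_{h'}$ with $h'\asymp h$. By Proposition 5.4(i),
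$$\mathbb E\sup_{|f|\le1}\|(1-P[I'])f(W)QP[I]\|_1\to0\qquad(k\to\infty),$$
uniformly in large $h$. This proves (i).

Let $\Gamma=\Pi_a-\Pi_{a^*}$. We show that $\Gamma$ almost anticommutes with $\Delta$ on the relevant window. Both $\Delta\Gamma$ and $\Gamma\Delta$ are supported in $h^2I'$, and
$$(\Pi_a+\Pi_{a^*})\Delta\Gamma+\Gamma\Delta(\Pi_a+\Pi_{a^*})=2\Pi_a\Delta\Pi_a-2\Pi_{a^*}\Delta\Pi_{a^*}.$$
By (6) and (13), there is thus $\delta_1>0$ with
$$\|Q'(\Delta\Gamma+\Gamma\Delta)Q'\|_2\le e^{-(\varrho(a)+\delta_1)h}.\tag{14}$$
Choose $0<\delta_2<\min(\delta,\delta_1,r_2-\varrho(a))$, and let $Q''$ be the window defined with $\delta_2$ in place of $\delta$. Then $\Gamma\approx Q''\Gamma Q''$. On this window $|z-1|\ge\varepsilon$, where $\varepsilon=e^{-(\varrho(a)+\delta_2)h}$.

Left and right multiplication by $W$ are commuting unitaries on the Hilbert–Schmidt operators. Call their spectral variables $z$ and $z'$. The anticommutator with $\Delta$ is multiplication by $z+z'-2$. If $z,z'$ lie in the window and on the same side of the real axis, then $|z+z'-2|\ge\varepsilon$. So (14) implies
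$$P_{\mathrm F}\Gamma P_{\mathrm F}\approx0,\qquad(1-P_{\mathrm F})\Gamma(1-P_{\mathrm F})\approx0.\tag{15}$$

It follows that $P_{\mathrm F}\Gamma+\Gamma P_{\mathrm F}\approx\Gamma$, and hence $\Pi_aP_{\mathrm F}\Pi_a\approx\frac12\Pi_a$. Thus $\|P_{\mathrm F}\Pi_a\|_2^2\to m/2$ and $\|\Pi_aP_{\mathrm F}\Pi_a\|_2^2\to m/4$. Together with (i), this proves (ii).

If $z,z'$ lie on opposite sides of the real axis, then $|z-z'|\ge\varepsilon$. The average of $(\bar zz')^n$ over $0\le n<t$ is then at most $2/(t\varepsilon)$ in modulus, which tends to zero. By (15), the time average of $W^{-n}\Gamma W^n$ tends to zero in Hilbert–Schmidt norm. Finally,
$$\operatorname{tr}(\Pi_aW^{-n}\Gamma W^n)=\|\Pi_aW^n\Pi_a\|_2^2-\|\Pi_{a^*}W^n\Pi_a\|_2^2.$$
By (i), the sum of the two terms on the right tends to $m$, uniformly in $n$. This proves (iii). ∎

Define
$$p_n(x)=\mathbb E\|P_xW^nP_0\|_2^2,\qquad\bar p_t(x)=\frac1t\sum_{n=0}^{t-1}p_n(x).$$
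Divided by $2d$, these are the position distributions of a walker that starts at the origin with a uniformly random internal state. Let $n_c\in\{0,1,2\}$ be the number of critical points. Sums over $\zeta$ run over these points.

**Theorem 6.2.** *As $R\to\infty$, uniformly in $t\ge2$,*
$$R\sum_{|x|>R}\bar p_t(x)=m\sum_\zeta F\Big(\frac{\sigma_\zeta^2R}{\log^2t}\Big)+o(1).\tag{16}$$
*If $n_c\ge1$, then as $t\to\infty$*
$$\sum_x|x|\,\bar p_t(x)\sim\frac{mn_c}3\log\log t,\qquad\sum_x|x|^q\,\bar p_t(x)\sim\frac{m\,\mathbb E\ell^q}{2q-2}\sum_\zeta\Big(\frac{\log t}{\sigma_\zeta}\Big)^{2q-2}\quad(q>1).$$
*The moments of order $0<q<1$ stay bounded.*

*Proof.* Put $h=\sqrt R$. Let $\mathcal F$ be the map that keeps only those blocks $(x,y)$ of an operator with $0\le y<R$ and $|x-y|>R$. It is an orthogonal projection on the Hilbert–Schmidt operators. For bounded $f$ define the seminorm
$$[f]_R^2=\mathbb E\|\mathcal Ff(W)\|_2^2=R\sum_{|x|>R}\mathbb E\|P_xf(W)P_0\|_2^2.$$
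Since $W$ has range one, we may replace $W^n$ by $f_n(W)$, where $f_n(z)=z^n-z^{n\bmod2}$. This function satisfies $|f_n(z)|\le\min(2,n|z\mp1|)$.

Let $|f|\le2$. If $f$ is supported in a fixed closed set without critical points, then $[f]_R$ decays faster than any power of $R$, by Proposition 5.4(ii). If $f$ is supported in a window $A_{h'}$, then Proposition 5.4(i) gives
$$[f]_R^2\le C\|f\|_\infty^2\,\frac R{h'^2}\exp\Big(-c\Big(\frac R{h'^2}\Big)^{1/6}\Big).\tag{17}$$
Sum the seminorms over dyadic $h'$. For $n\le t$ we have $|f_n|\le e^{-h'/2}$ on the windows with $h'\ge2\log t$. Hence, for every $N$,
$$R\sum_{|x|>R}p_n(x)\le C_N\big(1+R/\log^2t\big)^{-N},\qquad n\le t.\tag{18}$$

It suffices to prove (16) along sequences with $h^{-1}\log t\to r_\infty\in[0,\infty]$. The case $r_\infty=0$ follows from (18). Otherwise take $0<r_1<r_2<r_\infty$. Near each critical point, assign to $z$ the level $-h^{-1}\log|z-\zeta|$. As $r_1\downarrow0$ and $r_2\uparrow r_\infty$, the levels outside $[r_1,r_2]$ contribute nothing in the limit, for the following reasons.

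- The levels below $r_1$ are negligible by (17).
- For $r_3>r_\infty$, the levels in $[r_2,r_3]$ contribute at most $4m\sigma_\zeta^2(r_2^{-2}-r_3^{-2})+o(1)$ to $[f_n]_R^2$, by Theorem 4.3. We may let $r_3\downarrow r_\infty$. If $r_\infty=\infty$, take $r_3=\infty$.
- On the levels above $r_3$, the functions $f_n$ with $n\le t$ tend to zero uniformly.

It remains to treat $Q=Q_{r_1}-Q_{r_2}$. Let $\mathcal A$ be the set of extrema $a\in[0,1]$ with $r_1<\varrho(a)<r_2$ and $|a-a^*|>1$. Each $\Pi_a$ is concentrated near $a$. Propositions 4.2 and 6.1(i) therefore give
$$\mathcal F\big(f(W)Q\big)=\sum_{a\in\mathcal A}\Pi_{a^*}f(W)\Pi_a+o(1)\tag{19}$$
in probability, in Hilbert–Schmidt norm, uniformly in $|f|\le2$.

The terms of this sum are asymptotically orthogonal. The sum is also asymptotically unchanged by left multiplication with $Q$. Hence it is asymptotically orthogonal to the contribution of the other critical point, if there is one.

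We have $\Pi_{a^*}W^{n\bmod2}\Pi_a\approx0$. By Proposition 6.1(iii), the time average of $\|\mathcal F(f_n(W)Q)\|_2^2$ therefore tends to $\frac m2\#\mathcal A$. Lemma 4.1 allows us to take expectations. Now (3) gives (16).

For the moments, write
$$\sum_x|x|^q\bar p_t(x)=\sum_{R\ge0}\big((R+1)^q-R^q\big)\sum_{|x|>R}\bar p_t(x).$$
For $q<1$ this is bounded by (18). For $q=1$, the terms with $R>\log^2t$ sum to $O(1)$, and the others are evaluated using $F(0)=1/6$. For $q>1$, use (16), dominated convergence by (18), and
$$q\int_0^\infty y^{q-2}F(y)\,dy=\frac{\mathbb E\ell^q}{2q-2}.\qquad∎$$

Thus a typical walker does not travel the distance $\log^2t$, as it does in Sinai's classical walk. Only a fraction of order $1/\log^2t$ gets that far, and this fraction dominates the moments of order $q>1$.

Now fill the negative quasi-energies with free fermions. The **entanglement entropy** of $L$ cells is
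$$S_L=\operatorname{tr}\,\mathsf s\big(P_{[0,L)}P_{\mathrm F}P_{[0,L)}\big),\qquad\mathsf s(p)=-p\log p-(1-p)\log(1-p),$$
where $P_{[0,L)}$ projects onto these cells.

**Theorem 6.3.** *As $L\to\infty$,*
$$\mathbb E\,S_L=\frac{mn_c\log2}{3}\,\log L+o(\log L).$$

*Proof.* The singular values of $Y=(1-P_{[0,L)})P_{\mathrm F}P_{[0,L)}$ are $y=\sqrt{p(1-p)}\le\frac12$, where $p$ runs over the eigenvalues of $P_{[0,L)}P_{\mathrm F}P_{[0,L)}$. Expansion at $p=0,\frac12,1$ shows that
$$|\mathsf s(p)-4y^2\log2|\le Cy\big(\tfrac12-y\big).$$
Consequently
$$\big|S_L-4\log2\,\|Y\|_2^2\big|\le C\Big(\tfrac12\|Y\|_1-\|Y\|_2^2\Big).\tag{20}$$

Apply the previous proof to $f=\mathbf 1(\operatorname{Im}z<0)$, with $r_\infty=\infty$ and with Proposition 6.1(ii) in place of (iii). It gives $[f]_R^2\to mn_c/12$. Hence
$$\mathbb E\|Y\|_2^2=\sum_{R=0}^{L-1}\sum_{|x|>R}\mathbb E\|P_xP_{\mathrm F}P_0\|_2^2=\frac{mn_c}{12}\log L+o(\log L).\tag{21}$$

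For $\|Y\|_1$ we only need an upper bound, so we may split the spectrum and use the triangle inequality. The part away from the critical points contributes $O(1)$ in mean, by Proposition 5.4(ii). Near a critical point, use the windows $Q=Q_1-Q_2$ for dyadic $h$. All windows with $h^2\ge L$ together contribute $O(1)$, by Lemma 4.1.

Each remaining window contributes at most $2\,\mathbb E\|P_{<0}P_{\mathrm F}QP_{\ge0}\|_1$, where $P_{<0}$ and $P_{\ge0}$ are the half-line projections. By Proposition 5.4(i), replacing $P_{\ge0}$ by $P[0,k]$ changes this by an amount that is small for large $k$, uniformly in $h$. By Propositions 4.2 and 6.1(i), the truncated operator is asymptotically
$$\sum_{a^*<0<a<k,\ 1<\varrho(a)<2}\Pi_{a^*}P_{\mathrm F}\Pi_a.$$
Each term has rank at most $m$. By Proposition 6.1(ii), its trace norm is at most $m/2+o(1)$. The mean number of pairs with depth in $(1,2)$ that straddle the origin is
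$$\int_1^2\frac{\sigma^2}{r^3}\,\frac{r^2\,\mathbb E\ell}{\sigma^2}\,dr=\frac{\log2}3.$$
Lemma 4.1 again gives uniform integrability. So each window contributes at most $\frac m3\log2+o(1)$ as $h\to\infty$.

There are $\log L/(2\log2)+O(1)$ such windows for each critical point. Therefore
$$\mathbb E\|Y\|_1\le\frac{mn_c}6\log L+o(\log L).$$
By (21), the right side of (20) has mean $o(\log L)$, and the theorem follows. ∎

## 7. Examples

### 7.1 Split-step walks

For $d=1$ the split-step walk of [1] has
$$\gamma_x=\begin{pmatrix}\sin\theta_{1,x}&\cos\theta_{1,x}\\\cos\theta_{1,x}&-\sin\theta_{1,x}\end{pmatrix},$$
and $\tilde\gamma_x$ has the same form with angle $\theta_{2,x}$. Let all angles be independent, with two bounded densities of compact support in $(-\frac\pi2,\frac\pi2)$.

Put $\vartheta_i=\operatorname{artanh}(\sin\theta_i)$. The transfer matrices are $e^{-\vartheta_iX}$. Hence
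$$\pm1\text{ is critical}\iff\mathbb E\vartheta_1\pm\mathbb E\vartheta_2=0,\qquad\sigma^2=\operatorname{Var}\vartheta_1+\operatorname{Var}\vartheta_2.$$
These are the disordered versions of the lines $\theta_2\pm\theta_1=0$ on which the gaps close in [1].

Off these lines the walk is dynamically localized. On them, a walker with uniformly random initial spin has time-averaged mean square displacement
$$\frac12\sum_xx^2\,\bar p_t(x)\sim\frac{7n_c}{180}\,\frac{\log^2t}{\operatorname{Var}\vartheta_1+\operatorname{Var}\vartheta_2}.$$
Its mean distance from the origin is asymptotic to $\frac{n_c}6\log\log t$, for every strength of the disorder.

### 7.2 The random hopping and XX chains

Consider the Hamiltonian
$$(\mathsf H\psi)_n=c_n\psi_{n+1}+c_{n-1}\psi_{n-1}$$
on $\ell^2(\mathbb Z)$. The couplings $c_n$ are i.i.d., with a bounded density of compact support in $(0,\infty)$. We take the cells to be the pairs of sites $\{2x-1,2x\}$.

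**Theorem 7.1.** *Theorems 4.3, 6.2 and 6.3 hold with $\mathsf H$ in place of $W-\zeta$, with $e^{-in\mathsf H}$ in place of $W^n$, and with $P_{\mathrm F}=\mathbf 1(\mathsf H<0)$. The parameters are $m=n_c=1$ and $\sigma^2=2\operatorname{Var}\log c_0$. In particular, in the ground state of the XX spin chain with couplings $c_n$, the mean entanglement entropy of $L$ consecutive spins is asymptotic to $\frac{\log2}3\log L$.*

*Proof.* The vectors $u_n=(c_{n-1}\psi_n,\psi_{n-1})$ satisfy
$$u_{n+1}=\begin{pmatrix}E&-1\\1&0\end{pmatrix}\begin{pmatrix}1/c_{n-1}&0\\0&c_{n-1}\end{pmatrix}u_n+\big(((\mathsf H-E)\psi)_n,\,0\big).$$
Two steps give (1) for $u(x)=u_{2x}$. The matrices $M_x(E)$ are i.i.d. and polynomial in $E$. They lie in $SL(2,\mathbb R)$, which is unitarily conjugate to $SU(1,1)$, with real lines as the Lagrangian subspaces.

At $E=0$ we have
$$-M_x(0)=\operatorname{diag}\big(c_{2x}/c_{2x-1},\ c_{2x-1}/c_{2x}\big).$$
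So Lemma 3.1 holds with a constant frame, zero drift and the stated variance.

Let $E\ne0$. The diagonal factor moves every line except the two axes. Each axis is taken off the axes within two steps. Hence the image of any line after four steps is a non-constant analytic function of the couplings. This is the non-vanishing needed in Lemma 5.1, which now holds with $|E|$ in place of $|z^2-1|$. It also gives strong irreducibility. The group generated by the transfer matrices is non-compact, so Furstenberg's theorem supplies the positive Lyapunov exponent needed in Lemma 5.3.

The other arguments use only these facts, finite range and normality. In Proposition 6.1, replace $z+z'-2$ by $E+E'$, and the two half-circles by the two half-lines. In Theorem 6.2, use $f_n(E)=e^{-inE}-1$.

Finally, the Jordan–Wigner transformation identifies the entropy of an interval of spins with that of the same interval of fermions. Adding one site changes the entropy by at most $\log2$, which covers odd lengths. ∎
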